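\documentclass[leqno,twoside,11pt]{amsart}
\usepackage{amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Multistability of thin shells]
{Multistability of thin shells\\ and local minimizers\\ in three-dimensional elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct local minimizers, other than the rigid motions, of the 3d nonlinear
elastic energy of a homogeneous body subject to no forces and no boundary
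conditions. For every frame indifferent, nondegenerate material there are bodies
diffeomorphic to a ball with arbitrarily many smooth, injective, stable
equilibria. Every sufficiently thin shell whose mid-surface has an elliptic point
possesses a stable everted equilibrium. Neither convexity of the stored energy
nor any symmetry is assumed. The proofs rest on two facts: the space of $W^{2,2}$
isometric immersions of such a surface is disconnected, and minimizers of a
relaxed energy are smooth up to the free boundary when their energy does not
concentrate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we ask how many stable equilibria an unloaded elastic body may have.
Half of a tennis ball, or a piece of rubber hose, stays inside out once it has
been everted. These are the traditional illustrations of nonuniqueness in finite
elasticity \cite{Tr, Ci}, and Ball's list of open problems
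\cite[Problem 9]{Ba} asks for general methods of proving the existence of local
minimizers which are not global. We give such a method for thin shells, and apply
it to shells of arbitrary geometry and material.

\medskip

Let $S\subset\R^3$ be a smooth, compact, connected and oriented embedded surface,
with smooth (possibly empty) boundary. We write $\vec n$ for its unit normal,
$\Pi=\nabla\vec n$ for its shape operator, and $\pi(x+t\vec n(x))=x$. Our bodies
are shells of small thickness $h$ with a rounded edge. Fix an open convex set $P$
with smooth boundary, such that
$[1,\infty)\times(-\frac12,\frac12)\subset P\subset(0,\infty)\times(-\frac12,\frac12)$,
and put:
$$\Omega^h=\Big\{x+t\vec n(x);~~ x\in S,~~ \big(\dist_S(x,\partial S),\,t\big)\in hP\Big\}.$$
When $\partial S=\emptyset$, the last condition is read as $|t|<h/2$. The energy
of $u\in W^{1,2}(\Omega^h,\R^3)$ is:
\begin{equation}\label{energy}
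E^h(u)=\frac1h\int_{\Omega^h}W(\nabla u).
\end{equation}
Throughout, $W:\R^{3\times3}\longrightarrow[0,\infty]$ is a Borel function, of
class $\mathcal C^\infty$ near $SO(3)$, such that for some $c_0>0$ and all
$F\in\R^{3\times 3}$, $R\in SO(3)$:
\begin{equation}\label{W}
W(\Id)=0,\qquad W(RF)=W(F),\qquad W(F)\ge c_0\,\dist^2(F,SO(3)).
\end{equation}
In particular $W$ may be infinite when $\det F\le0$, and need not be convex in
any sense. The global minimizers of $E^h$ are the rigid motions $z\mapsto Rz+c$,
$R\in SO(3)$. By a {\em stable equilibrium} we mean a map
$u\in\mathcal C^\infty(\bar\Omega^h,\R^3)$ with $\det\nabla u>0$, which solves:
\begin{equation}\label{EL}
\mathrm{div}\,DW(\nabla u)=0\quad\mbox{in }\Omega^h,\qquad
DW(\nabla u)\,\vec n_{\partial\Omega^h}=0\quad\mbox{on }\partial\Omega^h,
\end{equation}
and which minimizes $E^h$ among all $W^{1,2}$ maps in some $L^2$ neighborhood of
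$u$. It is then also a local minimizer in the usual weak and strong senses.

The classical results on eversion reduce (\ref{EL}) to an ordinary differential
equation. Ericksen \cite{Er}, Antman \cite{An} and Szeri \cite{Sz} treated in this
way complete spherical shells, which have no edge. For a tube \cite{Sz} the same
ansatz does not meet the traction condition pointwise at the ends. Everted
spherical caps have been obtained within a shell model \cite{SV}, and studied
numerically and experimentally in \cite{TJHV}. None of these works proves
minimality with respect to general three-dimensional perturbations.

In another direction, Post and Sivaloganathan \cite{PS} and Taheri \cite{Ta} found
local minimizers by minimizing in homotopy classes. This requires prescribed
boundary values, a domain of nontrivial topology and a polyconvex or quasiconvex
energy. The recent preprint \cite{NU} exhibits two smooth equilibria for a pure
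displacement problem on a ball, with a strictly polyconvex $W$.

\medskip

Our first result holds for every material, on a topologically trivial body:

\begin{theorem}\label{th_multi}
Assume (\ref{W}) and let $k\ge1$. There exists a shell $\Omega^h$, whose closure
is diffeomorphic to the closed ball, with $2^k$ stable equilibria. All of them are
embeddings of $\bar\Omega^h$, and no two differ by a rigid motion.
\end{theorem}

The topology which separates these equilibria is that of the space of isometric
immersions of the mid-surface:
$$\A=\big\{y\in W^{2,2}(S,\R^3);~~(\nabla y)^T\nabla y=\Id\mbox{ a.e. in }S\big\}.$$
For $y\in\A$ let $\vec N_y=\partial_{\tau_1}y\times\partial_{\tau_2}y$, where
$\tau_1,\tau_2$ are orthonormal and $\tau_1\times\tau_2=\vec n$, and let
$\Pi_y=(\nabla y)^T\nabla\vec N_y$. The {\em mirror image} of $S$, that is the
restriction to $S$ of a reflection of $\R^3$, belongs to $\A$ and has
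$\Pi_y=-\Pi$. We put:
$$\|u\|_h=\Big(\frac1h\int_{\Omega^h}|u|^2\Big)^{1/2},$$
and call $y\in\A$ {\em a limit} of the deformations $u^h$ if
$\|u^h-c^h-y\circ\pi\|_h\to0$ along a sequence $h\to0$, for some $c^h\in\R^3$.
Friesecke, James, Mora and M\"uller \cite{FJMM} proved that the $\Gamma$-limit of
the shell energies divided by $h^2$ is the bending functional:
\begin{equation}\label{I}
I(y)=\frac1{24}\int_S\Q_2(x,\Pi_y-\Pi)~\mathrm dx,\qquad y\in\A.
\end{equation}
Here $\Q_2(x,B)$ is the minimum of $\Q_3(F)=D^2W(\Id)(F,F)$ over all $F$ whose
tangential minor at $x$ is $B$. It is uniformly positive definite on symmetric
$B$. We call $W$ {\em isotropic} if
$\Q_3(F)=2\mu|\mathrm{sym}\,F|^2+\lambda(\tr F)^2$ with $\lambda,\mu>0$.

A single elliptic point is enough for a thin shell to be bistable:

\begin{theorem}\label{th_evert}
Assume (\ref{W}) and let $U$ be a connected component of the set
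$\{x\in S\setminus\partial S;~\det\Pi(x)>0\}$, supposed nonempty. For all small
$h$, the shell $\Omega^h$ has a stable equilibrium $u^h$ such that $E^h(u^h)/h^2$
converges to a positive number. For every limit $y$ of $u^h$, the form $\Pi_y$ is
definite on $U$, with the sign opposite to that of $\Pi$. Moreover, $u^h$ is an
embedding in each of the following cases:
\begin{itemize}
\item[(i)] $S$ is closed and $\det\Pi>0$ everywhere,
\item[(ii)] $S$ is contained in a round sphere and $W$ is isotropic,
\item[(iii)] $S$ is the graph of $\e f$ over the closed unit disk, where $f$ is
smooth and $\e>0$ is small, depending on $f$ and $W$.
\end{itemize}
In cases (i) and (ii), every limit is a mirror image of $S$, up to a rigid motion.
\end{theorem}

Tubes have no elliptic points, and their stability has a different origin:

\begin{theorem}\label{th_tube}
Assume (\ref{W}) and let $S=\Gamma\times[0,L]$, where $\Gamma$ is a smooth simple
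closed planar curve of length $p$. Denote by $(s,z)$ the arclength and axial
coordinates.
\begin{itemize}
\item[(i)] If $L\ge100p$, then for all small $h$ there is a stable equilibrium
$u^h$ such that $E^h(u^h)/h^2$ converges to a positive number. For every limit
$y$, the vector $\partial_sy$ winds once around the average of $\partial_zy$, in
the sense opposite to that for $y=\mathrm{id}$.
\item[(ii)] If $\Gamma$ is a circle and $W$ is isotropic, then for every $L>0$ and
all small $h$ there is a stable equilibrium $u^h$ which is an embedding, and whose
limits are mirror images of $S$, up to a rigid motion.
\end{itemize}
\end{theorem}

\medskip

We now state the general principle behind these results. For $\M\subset\A$ let:
$$d(y,\M)=\inf_{y'\in\M}\|y-y'\|_{L^2(S)},\qquad
d_h(u,\M)=\inf_{y'\in\M}\|u-y'\circ\pi\|_h.$$
A nonempty set $\M\subset\A$, invariant under rigid motions, is an
{\em isolated minimum} of $I$ if $I$ equals a constant $m$ on $\M$ and if, for
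some $r>0$:
\begin{equation}\label{isolated}
y\in\A,\quad d(y,\M)\le r,\quad I(y)\le m\qquad\Longrightarrow\qquad y\in\M.
\end{equation}

\begin{theorem}\label{th_main}
Assume (\ref{W}) and let $\M$ be an isolated minimum of $I$. For all small $h$
there exists a stable equilibrium $u^h$ such that, as $h\to0$:
\begin{itemize}
\item[(i)] $u^h$ minimizes $E^h$ on the set $\{u;~d_h(u,\M)\le r\}$.
\item[(ii)] $d_h(u^h,\M)\to0$, $E^h(u^h)/h^2\to m$, and
$\dist(\nabla u^h,SO(3))\to0$ uniformly. All limits of $u^h$ belong to $\M$.
\item[(iii)] For every $r'\in(0,r]$ one has:
$\liminf_{h\to0}\,\inf\{E^h(u)/h^2;~r'\le d_h(u,\M)\le r\}>m$.
\item[(iv)] If all elements of $\M$ are injective, then $u^h$ is an embedding for
small $h$.
\end{itemize}
\end{theorem}

The idea of producing local minimizers from a $\Gamma$-limit is due to Kohn and
Sternberg \cite{KS}. Their argument needs a lower semicontinuous functional, which
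$E^h$ in general is not. Even for polyconvex $W$ it would only give a Sobolev map
which is not known to satisfy (\ref{EL}), see \cite{Ba}. We therefore minimize a
relaxed energy lying below $E^h$ (section \ref{sec_relax}), and show that its
minimizer has uniformly small strain (section \ref{sec_reg}), so that the two
energies agree on it. The scaling $h^2$ is critical for this purpose, because it
allows a strain of order one on a ball of radius $h$. Such concentration is
excluded in section \ref{sec_main}. Isolated minima are found in sections
\ref{sec_elliptic} and \ref{sec_tube}. In section \ref{sec_barrier} we show that
the equilibria of Theorem \ref{th_evert} are separated from the natural state by
an energy barrier much higher than their own energy.

\medskip

Our thresholds for $h$ are not explicit, and the rounding of the edge is used in
the regularity theory. It remains open which negatively curved shells are
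multistable, and how to treat self-contact when the limit surface is not embedded.

\section{A relaxation of the stored energy}\label{sec_relax}

In this and the next section, constants depend only on $W$. We use the rigidity
estimate of Friesecke, James and M\"uller \cite{FJM}: if $G$ is a bounded
Lipschitz domain and $v\in W^{1,2}(G,\R^3)$, then for some $R\in SO(3)$:
\begin{equation}\label{FJM}
\int_G|\nabla v-R|^2\le C\int_G\dist^2(\nabla v,SO(3)).
\end{equation}
The constant is invariant under dilations of $G$, and uniform for domains which
are uniformly bi-Lipschitz equivalent to a ball.

A smooth bounded domain $D\subset\R^3$ will be called {\em regular} if, in
suitable Cartesian coordinates centered at any point of $\partial D$, we have
$D\cap B_{20}=\{x\in B_{20};~x_3>\gamma(x_1,x_2)\}$, where $\gamma(0)=0$,
$\nabla\gamma(0)=0$ and $|\nabla^2\gamma|+|\nabla^3\gamma|\le10^{-3}$. For
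$x\in\bar D$ and $r\le6$, the set $D_r(x)=D\cap B_r(x)$ is then star-shaped with
respect to a ball of radius $r/8$. Hence (\ref{FJM}) and the Sobolev-Poincar\'e
inequality hold on $D_r(x)$ with universal constants. Let:
$$X(x)=\big\{\varphi\in W^{1,2}(D,\R^3);~~\varphi=0\mbox{ outside }B_4(x)\big\}.$$
Apply (\ref{FJM}) on $D_6(x)$ to $\mathrm{id}+\varphi$, where $\varphi\in X(x)$.
Its gradient equals $\Id$ on a set whose measure is bounded below, so $R$ may be
replaced by $\Id$:
\begin{equation}\label{rigid}
\int_D|\nabla\varphi|^2\le C_*\int_D\dist^2(\Id+\nabla\varphi,SO(3)),\qquad
\int_D|\nabla\varphi|^2\le C_*\int_D|\mathrm{sym}\,\nabla\varphi|^2.
\end{equation}
The second (Korn's) inequality follows from the first, applied to $t\varphi$ with
$t\to0$. Both hold for $D=\R^3$ as well.

\begin{lemma}\label{lem_coercive}
Let $\hat W$ be a Borel function which equals $W$ near $SO(3)$ and satisfies
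$\hat W\ge c_1\dist^2(\cdot,SO(3))$ with $c_1>0$. There exist $\delta,c>0$,
depending only on $\hat W$, such that for all $\varphi\in X(x)$ and all measurable
matrix fields $F$ with $|F-\Id|\le\delta$:
$$\int_D\hat W(F+\nabla\varphi)-W(F)-DW(F):\nabla\varphi~\ge~c\int_D|\nabla\varphi|^2.$$
Here $D$ is any regular domain, or $\R^3$.
\end{lemma}

\begin{proof}
Put $g(F,G)=\hat W(F+G)-W(F)-DW(F):G$, and let $\delta\le\eta$ be small. If
$|G|\le\eta$, then Taylor's formula gives
$|g(F,G)-\frac12\Q_3(G)|\le C\eta|G|^2$. Using this both at $F$ and at $\Id$, we get:
$$g(F,G)\ge\hat W(\Id+G)-C\eta|G|^2\ge c_1\dist^2(\Id+G,SO(3))-C\eta|G|^2.$$
If $|G|\ge\eta$, then:
$$g(F,G)\ge\frac{c_1}2\dist^2(\Id+G,SO(3))-C\delta^2-C\delta|G|
\ge\frac{c_1}2\dist^2(\Id+G,SO(3))-C\frac\delta\eta|G|^2.$$
Choose first $\eta$ and then $\delta$, so that both error terms are at most
$c_1|G|^2/(4C_*)$. The claim follows from (\ref{rigid}).
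\end{proof}

\begin{lemma}\label{lem_relax}
There exists a frame indifferent, quasiconvex function $\tilde W\le W$, equal to
$W$ near $SO(3)$, such that for all $F,F'$:
\begin{equation}\label{tildeW}
\begin{split}
&c\,\dist^2(F,SO(3))\le\tilde W(F)\le C\,\dist^2(F,SO(3)),\\
&|\tilde W(F)-\tilde W(F')|\le C(1+|F|+|F'|)\,|F-F'|.
\end{split}
\end{equation}
The functional $\int\tilde W(\nabla u)$ is weakly lower semicontinuous in $W^{1,2}$.
\end{lemma}

\begin{proof}
For large $C_0$, the function $\hat W=\min\{W,C_0\dist^2(\cdot,SO(3))\}$ satisfies
the assumptions of Lemma \ref{lem_coercive}. Let $\tilde W$ be its quasiconvex
envelope, which is given by \cite[Theorem 6.9]{Da}:
$$\tilde W(F)=\inf\Big\{\fint_{B_1}\hat W(F+\nabla\varphi);~~
\varphi\in W^{1,\infty}_0(B_1,\R^3)\Big\}.$$
It is frame indifferent and $\tilde W\le\hat W$. By (\ref{FJM}) and Jensen's
inequality, each of the averages above is at least $c\,\dist^2(F,SO(3))$. By Lemma
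\ref{lem_coercive}, it is at least $W(F)$ when $|F-\Id|\le\delta$. The Lipschitz
bound and the lower semicontinuity hold for all nonnegative quasiconvex functions
of quadratic growth \cite{Da, AF}.
\end{proof}

\begin{remark}
That small strains are unaffected by relaxation is known in various forms, see
\cite{Zh, CDKM, NS}. In \cite{CDKM, NS} it is obtained by adding a null Lagrangian
to $W$. We argued through (\ref{rigid}) since our variations do not vanish on
$\partial D$.
\end{remark}

\section{Regularity of minimizers up to the free boundary}\label{sec_reg}

We prove here the following estimate, whose constants do not depend on the size
of $D$:

\begin{theorem}\label{th_reg}
There exists $\e>0$ with the following property. Let $D$ be regular, and assume
that $u\in W^{1,2}(D,\R^3)$ satisfies, for every $x\in D$:
\begin{itemize}
\item[(a)] $\int_D\tilde W(\nabla u)\le\int_D\tilde W(\nabla u+\nabla\varphi)$ for
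all $\varphi\in X(x)$ with $\|\varphi\|_{L^2}\le1$,
\item[(b)] $\int_{D_6(x)}\tilde W(\nabla u)\le\e$.
\end{itemize}
Then $u\in\mathcal C^\infty(\bar D)$, $\tilde W(\nabla u)=W(\nabla u)$, the map $u$
solves (\ref{EL}) in $D$, and:
\begin{equation}\label{pointwise}
\forall x\in D\qquad\dist^2(\nabla u(x),SO(3))+|\nabla^2u(x)|^2\le
C\int_{D_6(x)}\tilde W(\nabla u).
\end{equation}
\end{theorem}

We shall correct $u$ to an exact solution of an almost linear system. Let
$\LL=D^2W(\Id)$, so that $\LL G:G=\Q_3(G)\ge2c_0|\mathrm{sym}\,G|^2$. Take a smooth
cut-off function $\chi$ equal to $1$ for $|G|\le1$ and to $0$ for $|G|\ge2$, and
for a small $\rho>0$ define:
$$\sigma(G)=\LL G+\chi(G/\rho)\big(DW(\Id+G)-\LL G\big).$$
Then $\sigma(0)=0$, $|D\sigma-\LL|\le C\rho$, and $\sigma(G)=DW(\Id+G)$ for
$|G|\le\rho$.

\begin{lemma}\label{lem_schauder}
Let $\rho$ be small enough. If $f\in W^{1,2}(D,\R^3)$ satisfies
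$\int_D\sigma(\nabla f):\nabla\varphi=0$ for all $\varphi\in X(x_0)$, then:
$$\|\nabla f\|_{\mathcal C^{0,1/2}(D_3(x_0))}\le C\|\nabla f\|_{L^2(D_4(x_0))}.$$
\end{lemma}

\begin{proof}
{\bf 1.} We use Campanato's method \cite{Gi}. If $B_4(x_0)$ meets $\partial D$,
flatten the boundary by $x\mapsto(x_1,x_2,x_3-\gamma)$. The domain becomes,
locally, a half-space $H$; otherwise put $H=\R^3$. In the equation, $\sigma(G)$ is
replaced by $a(x,G)=\sigma(GM(x))M(x)^T$, with a matrix field $M$ which is
Lipschitz and close to $\Id$.

Fix $x$ in the image of $D_3(x_0)$ and $r\le1/2$. Let $H_r=H\cap B_r(x)$, let $A_r$
be the average of $\nabla f$ on $H_r$, and let
$\Phi(r)^2=\fint_{H_r}|\nabla f-A_r|^2$. With $T=a(x,A_r)$ and
$\LL_xG=\LL(GM(x))M(x)^T$, we have on $H_r$:
$$a(\cdot,\nabla f)=T+\LL_x(\nabla f-A_r)+e,\qquad
|e|\le C\rho|\nabla f-A_r|+Cr|\nabla f|.$$
By Korn's inequality in a half-space, $\LL_x$ is coercive on the maps
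$\varphi\in W^{1,2}(H)$ which vanish outside $B_r(x)$. There is hence a map $\zeta$
of this kind, with $\|\nabla\zeta\|_{L^2}\le C\|e\|_{L^2(H_r)}$, such that
$q(z)=f(z)-A_rz-\zeta(z)$ satisfies $\int(T+\LL_x\nabla q):\nabla\varphi=0$ for all
such $\varphi$.

The tangential derivatives of $q$ solve the same constant coefficient problem with
$T=0$, and the equation expresses $\partial_{33}q$ through the other second
derivatives. Repeated use of Caccioppoli's inequality thus gives
$\sup_{H_{r/2}}|\nabla^2q|^2\le Cr^{-2}\fint_{H_r}|\nabla q|^2$. For
$\theta\le1/2$ we obtain:
$$\Phi(\theta r)\le C\big(\theta+\rho\,\theta^{-3/2}\big)\Phi(r)
+C\theta^{-3/2}r\big(|A_r|+\Phi(r)\big).$$

\medskip

{\bf 2.} Choose $\theta$ and then $\rho$, so that the first coefficient is at most
$\theta^{1/2}/2$. Let $r_j=\theta^jr_0$ and $\Lambda=|A_{r_0}|+\Phi(r_0)$. Since
$|A_{r_{j+1}}-A_{r_j}|\le C\Phi(r_j)$, an induction shows that for a small fixed
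$r_0$ we have $\Phi(r_j)\le\theta^{j/2}\Lambda$ and $|A_{r_j}|\le C\Lambda$ for all
$j$. Campanato's characterization of H\"older spaces ends the proof.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{th_reg}.}

\noindent{\bf 1.} Fix $\rho$ so small that Lemma \ref{lem_schauder} applies, that
$\tilde W(F)=W(F)$ is smooth for $|F-\Id|\le2\rho$, that $\rho\le\delta$ for the
$\delta$ which Lemma \ref{lem_coercive} associates with $\tilde W$, and that
$|D\sigma-\LL|\le c_0/C_*$. For each $x\in D$ let $R_x$ be the rotation given by
(\ref{FJM}) on $D_6(x)$. We measure the large strains by:
$$\beta(x)=\int_{D_1(x)\cap\{|\nabla u-R_x|>\rho/2\}}|\nabla u-R_x|^2,\qquad
\beta=\sup_{x\in D}\beta(x)\le C\e,$$
and we will show that $\beta=0$.

Fix $x\in D$. By frame indifference we may assume that $R_x=\Id$. Let
$Z=D_4(x)\cap\{|\nabla u-\Id|>\rho\}$. For $x'\in D_4(x)$ we have
$|R_{x'}-\Id|\le C\sqrt\e\le\rho/2$, as seen by comparing both rotations with
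$\nabla u$ on $D_1(x')$. Thus $|\nabla u-R_{x'}|\ge\frac12|\nabla u-\Id|>\rho/2$ on
$Z$. Covering $D_4(x)$ with a bounded number of the sets $D_1(x')$, we get:
\begin{equation}\label{Z}
\int_Z|\nabla u-\Id|^2\le C\beta.
\end{equation}

\medskip

{\bf 2.} Let $\varphi\in X(x)$. Use (a) with $\pm t\varphi$, divide by $t$ and let
$t\to0^+$. By (\ref{tildeW}), the difference quotients are dominated by
$C(1+|\nabla u|+t|\nabla\varphi|)|\nabla\varphi|$. On $D_4(x)\setminus Z$ they
converge to $\pm\sigma(\nabla u-\Id):\nabla\varphi$, while on $Z$ we have
$1+|\nabla u|\le C|\nabla u-\Id|$. In view of (\ref{Z}):
\begin{equation}\label{almost}
\Big|\int_D\sigma(\nabla u-\Id):\nabla\varphi\Big|\le C\int_Z|\nabla u-\Id|\,|\nabla\varphi|
\le C\beta^{1/2}\|\nabla\varphi\|_{L^2}.
\end{equation}
By (\ref{rigid}) and the choice of $\rho$, the operator defined by $\sigma$ is
Lipschitz and strongly monotone on $u+X(x)$. Consequently, there exists
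$w\in X(x)$ such that $v=u-w$ satisfies:
\begin{equation}\label{w}
\forall\varphi\in X(x)\quad\int_D\sigma(\nabla v-\Id):\nabla\varphi=0,
\qquad\mbox{and}\qquad\int_D|\nabla w|^2\le C\beta,
\end{equation}
where the bound follows from (\ref{almost}). Lemma \ref{lem_schauder} gives
$|\nabla v-\Id|\le C\sqrt\e\le\rho/4$ on $D_3(x)$. In particular
$\sigma(\nabla v-\Id)=DW(\nabla v)$ there.

\medskip

{\bf 3.} We now prove a Caccioppoli inequality for $w$, in the manner of Evans
\cite{Ev}. On $D_3(x)$ put
$g(G)=\tilde W(\nabla v+G)-W(\nabla v)-DW(\nabla v):G$. Then $g(0)=0$ and:
\begin{equation}\label{g}
|g(G)-g(G')|\le C(|G|+|G'|)\,|G-G'|,
\end{equation}
by the smoothness of $W$ if $|G|,|G'|\le\rho$, and by (\ref{tildeW}) otherwise.

Let $x'\in D$, $B_{2r}(x')\subset B_3(x)$ and $r\le s<t\le2r$. Denote by $\bar w$
the difference between $w$ and its average on $D_{2r}(x')$. Take a cut-off function
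$\eta$ equal to $1$ on $B_s(x')$ and supported in $B_t(x')$, with
$|\nabla\eta|\le C/(t-s)$. Write $\varphi=\eta\bar w$ and $\psi=(1-\eta)\bar w$. As
$\|\varphi\|_{L^2}\le C\sqrt\e\le1$, we may compare $u$ with $u-\varphi$ in (a).
Since $\int DW(\nabla v):\nabla\varphi=0$, this yields
$\int g(\nabla w)\le\int g(\nabla\psi)$, with integrals taken over $D_t(x')$. By
Lemma \ref{lem_coercive} and (\ref{g}):
\begin{equation*}
\begin{split}
c\int|\nabla\varphi|^2&\le\int g(\nabla w-\nabla\psi)
\le\int g(\nabla w)+C\int(|\nabla w|+|\nabla\psi|)|\nabla\psi|\\
&\le C\int(|\nabla w|+|\nabla\psi|)|\nabla\psi|.
\end{split}
\end{equation*}
Because $\psi=0$ on $D_s(x')$, it follows that:
$$\int_{D_s(x')}|\nabla w|^2\le C\int_{D_t(x')\setminus D_s(x')}|\nabla w|^2
+\frac C{(t-s)^2}\int_{D_{2r}(x')}|\bar w|^2.$$
The hole filling iteration \cite[Chapter V]{Gi} and the Sobolev-Poincar\'e
inequality give:
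$$\fint_{D_r(x')}|\nabla w|^2\le\frac C{r^2}\fint_{D_{2r}(x')}|\bar w|^2
\le C\Big(\fint_{D_{2r}(x')}|\nabla w|^{6/5}\Big)^{5/3}.$$
Extend $|\nabla w|$ by $0$ outside $D$. The same reverse H\"older inequality then
holds for all concentric balls $B_r\subset B_{5r}\subset B_3(x)$. By Gehring's
lemma \cite[Chapter V]{Gi} and (\ref{w}), there is $q>2$, depending only on $W$,
such that:
\begin{equation}\label{gehring}
\int_{D_1(x)}|\nabla w|^q\le C\beta^{q/2}.
\end{equation}

\medskip

{\bf 4.} On the set which defines $\beta(x)$ we have
$|\nabla w|\ge\frac12|\nabla u-\Id|\ge\rho/4$. Hence (\ref{gehring}) implies
$\beta(x)\le C\beta^{q/2}$. Taking the supremum in $x$, we arrive at
$\beta\le C\e^{q/2-1}\beta$, and so $\beta=0$ when $\e$ is small.

By (\ref{w}) we now have $\nabla u=\nabla v$. Thus $u$ is a weak solution of
(\ref{EL}), and:
$$\|\nabla u-R_x\|^2_{\mathcal C^{0,1/2}(D_3(x))}\le C\int_{D_6(x)}\tilde W(\nabla u).$$
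The linearized problem has H\"older continuous coefficients, and it is coercive,
being close to that of linear elasticity. Difference quotients and the Schauder
estimates \cite{ADN} give (\ref{pointwise}), and then
$u\in\mathcal C^\infty(\bar D)$.
\qed

\section{From isometries to equilibria: a proof of Theorem \ref{th_main}}\label{sec_main}

Constants may from now on depend on $S$ and $P$. We first collect some elementary
facts. For $y\in\A$ one has $|\nabla^2y|\le C(1+|\Pi_y|)$, so the sublevel sets of
$I$ are bounded in $W^{2,2}$ modulo translations. If $y_j\rightharpoonup y$ in
$W^{2,2}$, then $y\in\A$ and $\Pi_{y_j}\rightharpoonup\Pi_y$ in $L^2$; in
particular $I$ is weakly lower semicontinuous. Finally, $\Pi_y$ determines $y$ up
to a rigid motion. Indeed, if $\Pi_y=\Pi_{y'}$, then the rotation fields
$R_y=\nabla y+\vec N_y\otimes\vec n$ satisfy $\nabla(R_{y'}R_y^T)=0$.

Let $\tilde E^h$ be the functional (\ref{energy}) with $\tilde W$ in place of $W$.
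For a compact connected surface $S'\subset S$ with smooth boundary, let
$(S')^h=\{x+t\vec n(x);~x\in S',~|t|<h/2\}$, and let $I(y;S')$ be the integral
(\ref{I}) taken over $S'$. We quote the result of \cite{FJMM} (see also
\cite[Theorem 3.1]{LP}) for the density $\tilde W$, which has the same form $\Q_3$
as $W$:

\begin{theorem}\label{th_FJMM}
(i) If $h^{-3}\int_{(S')^h}\tilde W(\nabla u^h)$ is bounded, then along a
subsequence and after adding constants,
$h^{-1}\int_{(S')^h}|u^h-y\circ\pi|^2\to0$ for a $W^{2,2}$ isometric immersion $y$
of $S'$, and $I(y;S')\le\liminf h^{-3}\int_{(S')^h}\tilde W(\nabla u^h)$.

(ii) Every such $y$ is the limit, in the same sense, of a sequence $u^h$ with
$h^{-3}\int_{(S')^h}\tilde W(\nabla u^h)\to I(y;S')$.
\end{theorem}

The rounding of the edge has no effect on this statement:

\begin{lemma}\label{lem_compact}
Assume that $\tilde E^h(u^h)\le Ch^2$. Then $u^h$ has a limit $y\in\A$. Along the
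corresponding subsequence, the lower bound in Theorem \ref{th_FJMM} (i) holds for
all $S'\subset S\setminus\partial S$, and:
$$I(y)\le\liminf\tilde E^h(u^h)/h^2,\qquad d_h(u^h,\M)\to d(y,\M),$$
for every nonempty set $\M\subset\A$ which is invariant under translations.
\end{lemma}

\begin{proof}
Let $S_\delta=\{x\in S;~\dist_S(x,\partial S)\ge\delta\}$, so that
$(S_\delta)^h\subset\Omega^h$ for $h\le\delta$. Applying Theorem \ref{th_FJMM} on
$S_\delta$ with $\delta\to0$, a diagonal argument gives a map $y$ with
$I(y;S_\delta)\le\liminf\tilde E^h(u^h)/h^2$ for all small $\delta$. Hence $y\in\A$
and the lower bounds hold.

For each $t$, the slice $\{x\in S;~x+t\vec n(x)\in\Omega^h\}$ is the interior of
some $S_\delta$ with $\delta\le h$. On these slices, the Poincar\'e inequality and
the embedding $W^{1,2}\subset L^4$ hold uniformly. As $\|\nabla u^h\|_h$ is
bounded, the part of $\Omega^h$ lying over $S\setminus S_\delta$ contributes at
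most $C\delta^{1/2}$ to $\|u^h-y\circ\pi\|_h^2$. Therefore $y$ is a limit of $u^h$.
The last claim follows since the elements of $\A$ are uniformly Lipschitz, and
$\|f\circ\pi\|_h\to\|f\|_{L^2(S)}$ uniformly for $f$ in bounded subsets of
$L^\infty(S)$.
\end{proof}

Injectivity will be deduced from the following observation, which is in the spirit
of \cite[Section 2.2]{HV}:

\begin{lemma}\label{lem_inj}
Let $G\subset\R^2$ be the plane, a closed half-plane or the closed unit disk. Let
$\xi,\xi'\in G$, $\ell=|\xi-\xi'|>0$ and $G'=G\cap B_{2\ell}(\xi)$. If
$f\in W^{2,2}(G',\R^3)$ satisfies $|(\nabla f)e|\ge c_2$ a.e., for all unit vectors
$e$, then with a universal constant $C$:
$$|f(\xi)-f(\xi')|\ge\big(c_2-C\|\nabla^2f\|_{L^2(G')}\big)\,\ell.$$
\end{lemma}

\begin{proof}
The set $G'$ is convex and contains a disk of radius $\ell/2$. If $A$ is the
average of $\nabla f$ on $G'$, then
$(\fint_{G'}|\nabla f-A|^4)^{1/4}\le C\|\nabla^2f\|_{L^2(G')}$. Hence
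$|Ae|\ge c_2-C\|\nabla^2f\|_{L^2(G')}$, and Morrey's inequality gives
$|f(\xi)-f(\xi')-A(\xi-\xi')|\le C\ell\|\nabla^2f\|_{L^2(G')}$.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{th_main}.}

\noindent{\bf 1.} Claim (iii) holds with $\tilde E^h$ in place of $E^h$. Otherwise
Lemma \ref{lem_compact} would give $y\in\A$ with $I(y)\le m$ and
$r'\le d(y,\M)\le r$, contradicting (\ref{isolated}). Since $\tilde E^h\le E^h$,
this proves (iii).

The set $\{u;~d_h(u,\M)\le r\}$ is closed in $L^2$ and invariant under
translations. For small $h$, it contains the restriction to $\Omega^h$ of the map
given by Theorem \ref{th_FJMM} (ii), for $S'=S$ and a fixed $y\in\M$. By Lemma
\ref{lem_relax}, $\tilde E^h$ has a minimizer $u^h$ on this set, and
$\limsup\tilde E^h(u^h)/h^2\le m$. By the previous paragraph $d_h(u^h,\M)\to0$.
Lemma \ref{lem_compact} and (\ref{isolated}) show that all limits of $u^h$ belong
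to $\M$, and that $\tilde E^h(u^h)/h^2\to m$.

\medskip

{\bf 2.} We claim that the energy does not concentrate. Namely, for any
$z_h\in\bar\Omega^h$ and $\ell_h\to0$:
\begin{equation}\label{noconc}
\lim_{h\to0}\frac1{h^3}\int_{\Omega^h\cap B_{\ell_h}(z_h)}\tilde W(\nabla u^h)=0.
\end{equation}
Suppose that these quantities exceed some $\kappa>0$ along a subsequence. We may
assume that $z_h\to x_0\in S$ and that $u^h$ has a limit $y\in\M$. Choose
$S'\subset S\setminus(\partial S\cup\{x_0\})$ with $I(y;S')\ge m-\kappa/2$. For
small $h$ the ball in (\ref{noconc}) is disjoint from $(S')^h$. Lemma
\ref{lem_compact} then gives $m\ge I(y;S')+\kappa$, which is a contradiction.

\medskip

{\bf 3.} The domains $h^{-1}\Omega^h$ are uniformly smooth. There is therefore a
small $a>0$, independent of $h$, such that $D=(ah)^{-1}\Omega^h$ is regular.
Consider on $D$ the map $z\mapsto(ah)^{-1}u^h(ahz)$. A variation of it whose
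$L^2(D)$ norm is at most $1$ changes $u^h$ by at most $Ch^2$ in $\|\cdot\|_h$. As
$d_h(u^h,\M)\to0$, assumption (a) of Theorem \ref{th_reg} holds for small $h$.
Assumption (b) follows from (\ref{noconc}). We conclude that $u^h$ is a smooth
solution of (\ref{EL}), and:
\begin{equation}\label{scaled}
\dist^2(\nabla u^h(z),SO(3))+h^2|\nabla^2u^h(z)|^2\le
\frac C{h^3}\int_{\Omega^h\cap B_{6ah}(z)}\tilde W(\nabla u^h),
\end{equation}
where the right hand side tends to $0$ uniformly in $z\in\Omega^h$. For every $u$
with $d_h(u,\M)\le r$:
$$E^h(u)\ge\tilde E^h(u)\ge\tilde E^h(u^h)=E^h(u^h).$$
This proves (i) and (ii). The last inequality applies to all $u$ with
$\|u-u^h\|_h\le r/2$, so $u^h$ is a stable equilibrium.

\medskip

{\bf 4.} To prove (iv), suppose that $u^h(z_h)=u^h(z_h')$ along a subsequence, with
$z_h,z_h'\in\bar\Omega^h$ and $\ell_h=|z_h-z'_h|>0$. Any two points of
$\bar\Omega^h$ are joined in $\bar\Omega^h$ by a path whose length is at most $C$
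times their distance. The maps $u^h$ are thus uniformly Lipschitz, and we may
assume that $u^h-y\circ\pi\to0$ uniformly, with $y\in\M$. Since $y$ is injective,
$\ell_h\to0$.

If $\ell_h/h$ is bounded, then by (\ref{scaled}) the gradient $\nabla u^h$ differs
from one rotation by $o(1)$ on the path joining $z_h$ to $z_h'$. Hence
$|u^h(z_h)-u^h(z_h')|=(1+o(1))\ell_h$, a contradiction.

We may therefore assume that $\ell_h/h\to\infty$ and $z_h\to x_0\in S$. Choose
points $x_h,x_h'\in S_h$, in the notation of Lemma \ref{lem_compact}, within
distance $Ch$ of $z_h,z_h'$. Then $|u^h(x_h)-u^h(x_h')|\le Ch$. Take a chart of $S$
at $x_0$. If $x_0\in\partial S$, let its second coordinate be the distance to
$\partial S$, so that $S_h$ is locally a half-plane. Let $f$ be the restriction of
$u^h$ to $S_h$, read in this chart, and let $G'$ be the set which Lemma
\ref{lem_inj} associates with $x_h,x_h'$. By (\ref{scaled}), Fubini's theorem and
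(\ref{noconc}):
$$\int_{G'}|\nabla^2f|^2\le C\ell_h^2+\frac C{h^3}
\int_{\Omega^h\cap B_{C\ell_h}(z_h)}\tilde W(\nabla u^h)\to0.$$
Lemma \ref{lem_inj} gives $|u^h(x_h)-u^h(x_h')|\ge c\ell_h$, again a contradiction.
Hence $u^h$ is an injective immersion of the compact set $\bar\Omega^h$.
\qed

\section{Shells with elliptic points: a proof of Theorems \ref{th_multi} and
\ref{th_evert}}\label{sec_elliptic}

A nonempty set $\K\subset\A$, invariant under rigid motions, will be called a
{\em well} if both $\K$ and $\A\setminus\K$ are sequentially weakly closed in
$W^{2,2}$.

\begin{lemma}\label{lem_well}
The minimizers of $I$ on a well $\K$ form an isolated minimum $\M$. If
$\mathrm{id}\notin\K$, then $m=\min_\K I>0$.
\end{lemma}

\begin{proof}
By the direct method, $\M$ is nonempty, and it is weakly compact modulo
translations. If (\ref{isolated}) failed for every $r$, there would be
$y_j\notin\M$ with $I(y_j)\le m$ and $d(y_j,\M)\to0$. Then $y_j\notin\K$, while
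after translations a subsequence converges weakly to an element of $\M\subset\K$.
This is impossible. Finally, $I$ vanishes only on the rigid motions.
\end{proof}

We rely on the following theorem of Hornung and Vel\v ci\'c
\cite[Theorem 2.1]{HV}, whose proof builds on work of \v Sver\'ak: a $W^{2,2}$
isometric immersion into $\R^3$ of a smooth metric of positive Gauss curvature is
smooth in the interior.

Let $U$ be as in Theorem \ref{th_evert} and let $y\in\A$. Then $\Pi_y$ is
continuous on $U$ and $\det\Pi_y=\det\Pi>0$, so $\Pi_y$ is definite and has one
sign on all of $U$. Put $s_U(y)=1$ if this is the sign of $\Pi$, and $s_U(y)=-1$
otherwise.

\begin{lemma}\label{lem_sign}
The function $s_U:\A\longrightarrow\{-1,1\}$ is sequentially weakly continuous.
\end{lemma}

\begin{proof}
The number $\int_U\tr\Pi_y$ depends weakly continuously on $y$, and its sign is
that of $\Pi_y$. Its modulus is at least $2\int_U(\det\Pi)^{1/2}>0$.
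\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{th_evert}.}

\noindent{\bf 1.} The set $\K=\{y\in\A;~s_U(y)=-1\}$ contains the mirror image of
$S$, but not the identity. By Lemma \ref{lem_sign} it is a well. The first part of
the theorem follows from Lemma \ref{lem_well} and Theorem \ref{th_main}. By Theorem
\ref{th_main} (iv), it remains to check that the minimizers of $I$ on $\K$ are
injective.

In case (i), all $y\in\A$ are smooth. By Cohn-Vossen's theorem on the rigidity of
ovaloids \cite{Sp}, $\K$ consists of the rigid motions of the mirror image.

\medskip

{\bf 2.} For isotropic $W$, the form $\Q_2(x,B)$ is a positive constant multiple
of:
\begin{equation}\label{iso}
e(B)=(1-\nu)|B|^2+\nu(\tr B)^2=(\tr B)^2-2(1-\nu)\det B,
\end{equation}
where $\nu=\lambda/(2\lambda+2\mu)\in(0,1/2)$. In case (ii) we may assume that
$\Pi=\Id$. For $y\in\K$, the form $B=-\Pi_y$ is positive and $\det B=1$. Hence
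$T=\tr B+2\ge4$, with equality only for $B=\Id$. Since
$\tr(B+\Id)=\det(B+\Id)=T$, we get:
$$e(\Pi_y-\Pi)=T^2-2(1-\nu)T,$$
which is strictly increasing for $T\ge4$. The minimizers are therefore the maps
with $\Pi_y=-\Pi$, that is the rigid motions of the mirror image.

\medskip

{\bf 3.} In case (iii) we have $|\Pi|\le C\e$, with constants independent of $\e$.
Comparison with the mirror image shows that a minimizer $y$ satisfies:
\begin{equation}\label{shallow}
I(y)\le C\e^2.
\end{equation}
Hence $\|\Pi_y\|_{L^2}\le C\e$. The map $\hat y(\xi)=y(\xi,\e f(\xi))$ on the unit
disk obeys $|(\nabla\hat y)e|\ge1$ for unit vectors $e$, and
$\|\nabla^2\hat y\|_{L^2}\le C\e$. By Lemma \ref{lem_inj}, it is injective for
small $\e$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{th_multi}.}

\noindent Let $f_1,\ldots,f_k$ be smooth functions with disjoint compact supports
in the unit disk, each having a nondegenerate maximum. Let $S$ be the graph of
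$\e\sum f_i$, and let $U_i$ be the component of $\{\det\Pi>0\}$ lying over the
maximum point of $f_i$. For $\alpha\in\{-1,1\}^k$ define:
$$y_\alpha\Big(\xi,\e\sum f_i(\xi)\Big)=\Big(\xi,\e\sum\alpha_if_i(\xi)\Big),\qquad
\K_\alpha=\{y\in\A;~s_{U_i}(y)=\alpha_i\mbox{ for all }i\}.$$
As the supports are disjoint, $y_\alpha$ is an isometry and
$\Pi_{y_\alpha}=\alpha_i\Pi$ over the support of $f_i$. Thus
$y_\alpha\in\K_\alpha$, and the $\K_\alpha$ are $2^k$ disjoint wells. Since
$I(y_\alpha)\le C\e^2$, the minimizers on each of them satisfy (\ref{shallow}). Fix
$\e$ so small that they are all injective.

For small $h$, Theorem \ref{th_main} gives stable equilibria $u^h_\alpha$ which are
embeddings, and whose limits lie in $\K_\alpha$. If two of them differed by a rigid
motion along a sequence $h\to0$, then two of the wells would intersect. Finally,
$\bar\Omega^h$ is diffeomorphic to a ball because $S$ is a disk.
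\qed

\section{Eversion of tubes: a proof of Theorem \ref{th_tube}}\label{sec_tube}

We view $y\in\A$ as a map on the strip $\R\times(0,L)$, which is $p$-periodic in
$s$. We write $\vec t=\partial_sy$ and $\vec b=\partial_zy$, and $\oint$ stands for
the integral in $s$ over one period.

\medskip

\noindent{\bf Proof of (i).}

\noindent{\bf 1.} By \cite{Pa, MP}, a $W^{2,2}$ isometric immersion of a rectangle
is of class $\mathcal C^1$ in the interior. Moreover, $\nabla y$ is constant either
on a neighborhood of any given interior point, or on a segment through it with both
ends on the boundary. Apply this on a very long rectangle contained in the strip.
The image of such a segment is straight, so its length is at most
$\mathrm{diam}\,y(S)$. It must therefore join the lines $z=0$ and $z=L$. If its
direction is $(a,1)$, then on it:
$$\vec w=a\vec t+\vec b=\frac1L\big(y(\mbox{upper end})-y(\mbox{lower end})\big).$$
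The images of the two boundary curves have diameters at most $p/2$. All the vectors
$\vec w$ hence lie in a set of diameter at most $\eta=p/L\le1/100$.

By periodicity, $\nabla y$ is not constant on the whole strip. So if it is constant
near a point, it takes the same value at some point of a segment as above. In this
way, $a$ and $\vec w=a\vec t+\vec b$ are defined at every interior point.

\medskip

{\bf 2.} Fix one of these vectors $\vec w_0$. As $\oint\vec t=0$, there is a point
where $\vec w_0\cdot\vec t=0$. At that point $|a|=|\vec w\cdot\vec t|\le\eta$, and
so $|\vec w|\le1+\eta$. Consequently, $|\vec w|\le1+2\eta$ and
$a^2=|\vec w|^2-1\le4\eta+4\eta^2$ everywhere. The oscillation of $\vec b$ is thus
at most $\eta+4(\eta+\eta^2)^{1/2}<1/2$.

Let $\vec e$ be the unit vector in the direction of the average of $\vec b$. Its
angle with $\vec b$ is less than $\pi/6$, so $|\vec t\times\vec e|^2\ge3/4$. The
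winding number of $\vec t(\cdot,z)$ around $\vec e$ is then well defined and
independent of $z$. It equals:
$$\frac1{2\pi L}\int_S\frac{(\vec t\times\partial_s\vec t)\cdot\vec e}{|\vec t\times\vec e|^2}.$$
This integer is invariant under rigid motions and sequentially weakly continuous on
$\A$. It is $\pm1$ for the identity, and has the opposite value for the mirror
image. The level set containing the latter is a well, and we conclude by Lemma
\ref{lem_well} and Theorem \ref{th_main}.
\qed

\medskip

\noindent{\bf Proof of (ii).}

\noindent{\bf 1.} We may assume that $\Gamma$ is the unit circle and
$\Pi=\mathrm{diag}(1,0)$. Let $\M$ be the set of rigid motions of
$y_0(s,z)=(\cos s,\sin s,-z)$. By Theorem \ref{th_main}, it suffices to show that
$\M$ is an isolated minimum.

For $y\in\A$, denote by $k_1,k_2$ the diagonal entries of $-\Pi_y$ and by $\tau$
its off-diagonal entry. Then $\partial_s\vec t=k_1\vec N_y$ and
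$\partial_s\vec b=\tau\vec N_y$, and the Gauss equation $k_1k_2=\tau^2$ holds a.e.
\cite[Lemma 2.2]{HV}. Using (\ref{iso}) and $k_2=\tau^2-(k_1-1)k_2$, we find that
$e=e(\Pi_y-\Pi)$ satisfies:
\begin{equation}\label{tube}
\begin{split}
e&=(k_1+1)^2+k_2^2+2\tau^2+2\nu k_2\\
&\ge4k_1+2(1+\nu)\tau^2+(1-\nu)\big((k_1-1)^2+k_2^2\big).
\end{split}
\end{equation}
For $y_0$ we have $k_1=1$, $k_2=\tau=0$ and $\oint e=8\pi$.

\medskip

{\bf 2.} Suppose that for some $z$ the pair $(\vec t,\vec b)(\cdot,z)$ belongs to
$W^{1,2}$ and is uniformly close to that of $y_0$. On a small cap of the unit
sphere around $(0,0,-1)$, choose a smooth unit tangent field $f_1$, and let
$f_2(\vec b)=f_1(\vec b)\times\vec b$. Write
$\vec t=\cos\theta\,f_1(\vec b)+\sin\theta\,f_2(\vec b)$. The angle $\theta$
increases by $2\pi$ over a period, as it does for $y_0$, and:
$$k_1=\partial_s\theta+\omega(\partial_s\vec b),\qquad\mbox{where }\omega=f_2\cdot\mathrm df_1.$$
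Up to its sign, $\mathrm d\omega$ is the area form of the sphere. Take area
preserving coordinates $\xi=(\xi_1,\xi_2)$ on the cap, whose differential at the
center is an isometry. By Wirtinger's inequality, and since
$|\partial_s\vec b|=|\tau|$:
$$\Big|\oint k_1-2\pi\Big|=\frac12\Big|\oint\xi_1\partial_s\xi_2-\xi_2\partial_s\xi_1\Big|
\le\frac12\oint|\partial_s\xi|^2\le\frac12\Big(1+\frac\nu2\Big)\oint\tau^2,$$
provided that the cap is small enough. Together with (\ref{tube}), this yields:
\begin{equation}\label{circle}
\oint e\ge8\pi+\oint\Big(\nu\tau^2+(1-\nu)\big((k_1-1)^2+k_2^2\big)\Big).
\end{equation}

\medskip

{\bf 3.} Let $y_j\in\A$ converge to $y_0$ in $L^2$, with $I(y_j)\le I(y_0)$. We
have to show that $y_j\in\M$ for large $j$. The fields $F_j=\nabla y_j-\nabla y_0$
are bounded in $W^{1,2}(S)$ and tend to $0$ in $L^2(S)$. Therefore:
$$\sup_z\oint|F_j(\cdot,z)|^2\le C\|F_j\|_{L^2(S)}\|F_j\|_{W^{1,2}(S)}\to0.$$
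On almost every circle on which $\oint e\le8\pi$, we also have
$\oint|\partial_sF_j|^2\le C$. By interpolation, $F_j$ is uniformly small on all
these circles when $j$ is large, so that (\ref{circle}) applies to them. Hence
$\oint e\ge8\pi$ for a.e. $z$, with equality only if $\Pi_{y_j}=-\Pi$ on that
circle. The condition $I(y_j)\le I(y_0)$ now forces $\Pi_{y_j}=-\Pi$ a.e., that is
$y_j\in\M$.
\qed

\section{Energy barriers between the equilibria}\label{sec_barrier}

Theorem \ref{th_main} (iii) surrounds $u^h$ by a barrier of height proportional to
$h^2$. Leaving a well costs more than any multiple of $h^2$:

\begin{theorem}\label{th_barrier}
Let $u^h$ be the equilibria associated with a well $\K$ by Lemma \ref{lem_well} and
Theorem \ref{th_main}. Let $v^h$ be deformations with $E^h(v^h)\le Ch^2$, all of
whose limits lie outside $\K$. Then, for any paths
$\gamma^h:[0,1]\longrightarrow W^{1,2}(\Omega^h,\R^3)$ which join $u^h$ to $v^h$
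and are continuous in $L^2$:
$$\lim_{h\to0}~\sup_{t\in[0,1]}\frac1{h^2}E^h(\gamma^h(t))=+\infty.$$
\end{theorem}

\begin{proof}
Suppose that the suprema are bounded by $M$ along a subsequence, and let
$\K_M=\{y\in\K;~I(y)\le M\}$. This set and $\{y\in\A\setminus\K;~I(y)\le M\}$ are
disjoint, and both are compact in $L^2$ modulo translations. Their distance is
hence a positive number $2\delta$. By Lemma \ref{lem_compact},
$d_h(u^h,\K_M)\to0$ and $\liminf d_h(v^h,\K_M)\ge2\delta$. For small $h$, the path
$\gamma^h$ thus contains a point where $d_h(\cdot,\K_M)=\delta$. A limit $y$ of
these points satisfies $I(y)\le M$ and $d(y,\K_M)=\delta$, which is impossible.
\end{proof}

The theorem applies with $v^h=\mathrm{id}$ to the equilibria of Theorem
\ref{th_evert} and Theorem \ref{th_tube} (i), and to any two of the families
$u^h_\alpha$ constructed for Theorem \ref{th_multi}.

\begin{remark}
Consider any motion of the shell which is continuous in $L^2$, which starts from
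an everted equilibrium $u^h$ of Theorem \ref{th_evert}, and whose total (kinetic
and elastic) energy per unit thickness never exceeds $Mh^2$. However large the
fixed number $M$ is, for small $h$ such a motion cannot reach the natural state.
\end{remark}

\end{document}
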